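# A Jarník–Besicovitch theorem for improvements to Dirichlet's theorem in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Hausdorff dimension of the sets of ψ-Dirichlet non-improvable vectors and linear forms in ℝⁿ, for every n and every ψ with tψ(t) < 1 non-decreasing. For n ≥ 2 the formula has a phase transition. For general m×n matrices we determine the dimension when the rate at which tψ(t) approaches 1 is sufficiently small or sufficiently large. The least possible value of the dimension is (mn − m − n + gcd(m,n))/2.

## 1. Introduction

Let $d=m+n$ and let $\|\cdot\|$ be the supremum norm. A real $m\times n$ matrix $A$ is *ψ-Dirichlet* if the system
$$\|Aq-p\|^m<\psi(t),\qquad \|q\|^n<t \tag{1}$$
has a solution $p\in\mathbb Z^m$, $q\in\mathbb Z^n\setminus\{0\}$ for all large $t$. By Dirichlet's theorem, every $A$ has this property if $\psi(t)>1/t$. We assume throughout that
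$$\psi(t)=\frac{1-F(t)}{t},\qquad 0<F<1,\quad F\text{ non-increasing},$$
and we put
$$\tau=\liminf_{t\to\infty}\frac{-\log F(t)}{\log t}\in[0,\infty].$$
Let $\mathrm{NI}_{m,n}(\psi)$ be the set of matrices that are not ψ-Dirichlet.

### Previous results

For $m=n=1$, Kleinbock and Wadleigh [KW] showed that non-improvability is governed by products of two consecutive partial quotients, and they found the Lebesgue measure of $\mathrm{NI}_{1,1}(\psi)$. Hussain, Kleinbock, Wadleigh and Wang [HKWW] found its Hausdorff measure. In particular,
$$\dim_H\mathrm{NI}_{1,1}(\psi)=\frac2{2+\tau}.$$
This work started the dimension theory of products of digits [HWX, BHKW], which Bakhtawar and Rams [BR] recently extended to arbitrary weighted products in Gauss-like systems.

The question that motivated this theory makes sense for all $m,n$, where continued fractions are unavailable. It was raised for Lebesgue measure in [KW], and for Hausdorff measure at the end of [HKWW]. The Lebesgue problem was solved by Kleinbock, Strömbergsson and Yu [KSY] and Strömbergsson and Yu [SY]. The Hausdorff theory of the *inhomogeneous* analogue is also known [KK, BS, He], but it rests on a transference principle that gives nothing for (1). To our knowledge, $\dim_H\mathrm{NI}_{m,n}(\psi)$ was not known for any $(m,n)\neq(1,1)$ and any $\tau>0$.

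### New results

We solve the dimension problem completely for vectors and linear forms.

**Theorem 1.** For every $n\ge1$,
$$\dim_H\mathrm{NI}_{1,n}(\psi)=\dim_H\mathrm{NI}_{n,1}(\psi)=\frac{\frac{n(n+1)}2+1+\frac{(n-1)(n+2)}2\max(0,1-n\tau)}{n+1+n\tau}.$$

In the plane, for example, the dimension is $\frac{6-4\tau}{3+2\tau}$ for $\tau\le\frac12$ and $\frac4{3+2\tau}$ for $\tau\ge\frac12$.

For general matrices put
$$g=\gcd(m,n),\qquad \kappa=\frac{d^2+d-4}2,\qquad \delta=\frac{mn-m-n+g}2 .$$

**Theorem 2.** Let $m,n\ge1$.

(a) There is $\tau_0=\tau_0(m,n)>0$ such that for $0\le\tau<\tau_0$,
$$\dim_H\mathrm{NI}_{m,n}(\psi)=mn\Big(1-\frac{\kappa\tau}{d+mn\tau}\Big).$$

(b) For every $\tau\in[0,\infty]$,
$$\dim_H\mathrm{NI}_{m,n}(\psi)\ \ge\ \delta+\frac{g+d(d-g)/2}{d+mn\tau},$$
and equality holds when $\tau>d^2$.

Thus the dimension is at least $\delta$ however close $\psi$ is to $1/t$, and it equals $\delta$ when $\tau=\infty$. Note that $\delta\ge1$ when $m,n\ge2$. We do not determine the dimension for $m,n\ge2$ and $\tau_0\le\tau\le d^2$, nor the Hausdorff measure at the critical exponent.

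The following theorem replaces products of partial quotients. Let $K_r$ be the set of unimodular lattices in $\mathbb R^d$ with no nonzero vector of norm less than $1-r$. A *cycle* is a sequence $i_1,\dots,i_\ell$ of distinct indices, with $\ell\ge1$. Its *product* in a matrix $M$ is $M_{i_1i_2}M_{i_2i_3}\cdots M_{i_\ell i_1}$.

**Theorem 3.** There is $C=C(d)$ such that, for all sufficiently small $r\ge0$, every lattice in $K_r$ has the form $b\mathbb Z^d$ with $\det b=1$, $\|b-\mathrm{Id}\|\le1$, and every cycle product in $b-\mathrm{Id}$ at most $Cr$ in absolute value.

For $d=2$, the product $b_{12}b_{21}$ corresponds to the reciprocal of a product of two consecutive partial quotients. Conditions on the products $b_{ij}b_{ji}$ occur in [KSY]. Frijio [Fr] recently proved a sharp bound for the distance of a lattice to $K_0$ in terms of the overlap of cubes, also using coordinate subspaces of covolume one and an associated poset. We need the anisotropic statement above, and we prove it independently.

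**Conventions.** Implied constants may depend on $m,n,\tau,\varepsilon$, where $\varepsilon>0$ is arbitrarily small and may change from line to line. We write $[d]=\{1,\dots,d\}$, and $\mathbb R^S$ for the coordinate subspace indexed by $S\subset[d]$.

## 2. Nearly critical lattices

A *Hajós matrix* is a matrix that is upper triangular and unipotent with respect to some ordering of $[d]$. It is *reduced* if its off-diagonal entries lie in $[-\frac12,\frac12]$. Hajós's theorem [Ha] says that $K_0$ consists of the lattices $u\mathbb Z^d$ with $u$ a Hajós matrix. By column operations, $u$ can be taken reduced.

Let $u$ be reduced, with columns $u_j$, and let $\Lambda=u\mathbb Z^d$. Let $\preceq$ be the partial order generated by the rule that $i\preceq j$ if $u_{ij}\ne0$. Put
$$D_j=\{i:i\preceq j\},\qquad Z_j=\{z\in\Lambda\cap\mathbb R^{D_j}: z_j=1,\ |z_i|<1\text{ for }i\ne j\}.$$

**Lemma 4.**

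(a) A set $S$ is a down-set for $\preceq$ if and only if $\Lambda\cap\mathbb R^S$ is a lattice of covolume one in $\mathbb R^S$. In particular, $\preceq$ depends only on $\Lambda$.

(b) $Z_j$ spans $\mathbb R^{D_j}$, and the $j$-th standard basis vector is a convex combination of the elements of $Z_j$ with all weights positive.

(c) If $j$ covers $i$, then $u_{ij}\neq0$, and every $z\in\Lambda\cap\mathbb R^{D_j}$ with $z_j=1$ has $z_i\equiv u_{ij}\pmod 1$.

*Proof.* Assume that $u$ is upper triangular. Then the last nonzero coordinate of any nonzero vector of $\Lambda$ is an integer.

(a) If $S$ is a down-set, the $u_j$ with $j\in S$ form a unitriangular basis of $\Lambda\cap\mathbb R^S$.

Conversely, suppose that the covolume is one. Then $\Lambda\cap\mathbb R^S$ has a triangular basis with positive integer diagonal, hence a unitriangular basis. Given $j\in S$, use this basis to clear the last nonzero coordinate of $u_j$ repeatedly, for as long as its index lies in $S$. Coordinates outside $S$ do not change, and they have modulus at most $\frac12$, so none of them can become the last nonzero coordinate. The process therefore ends at $0$, and $u_j\in\mathbb R^S$.

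(b) Start from $u_j$. For each $i\prec j$, in decreasing order of the index, add an integer multiple of $u_i$ to bring the $i$-th coordinate into $(-1,1)$. Either the only possible value is $0$, or there are two values $\theta$ and $\theta-1$. In the second case choose them with probabilities $1-\theta$ and $\theta$. The outcomes are exactly the elements of $Z_j$, and their mean is the $j$-th standard basis vector.

Let $S\subset D_j$ be the union of the supports of the elements of $Z_j$. For each $i\in S\setminus\{j\}$, two outcomes have a difference whose last nonzero coordinate is a $1$ in position $i$. These differences and $u_j$ form a unitriangular basis of $\Lambda\cap\mathbb R^S$. By (a), $S$ is a down-set, so $S=D_j$.

(c) A covering relation must be one of the generating relations, so $u_{ij}\ne0$. If $z=\sum_{l\in D_j}c_lu_l$, then $z_j=c_j$ and $z_i=c_i+c_ju_{ij}$. ∎

### Proof of Theorem 3

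Suppose that there is a sequence of counterexamples $\Lambda_\nu\in K_r$, with $r=r_\nu\to0$ and $C=\nu$. By Mahler's criterion we may assume that $\Lambda_\nu\to\Lambda=u\mathbb Z^d\in K_0$, with $u$ reduced. In this proof, constants may depend on the sequence but not on $\nu$. Write
$$\Lambda_\nu=(1-r)(\mathrm{Id}+H)\Lambda,\qquad H\to0,\qquad \det(\mathrm{Id}+H)=1+O(r).$$
Regard the rows $H_i$ as linear forms. Nonzero vectors of $(\mathrm{Id}+H)\Lambda$ have norm at least $1$. Hence, for large $\nu$:

$(*)$ If $z\in\Lambda$ and $\|z\|=1$, there is $i$ with $|z_i|=1$ and $z_iH_i(z)\ge0$.

Put $M_{ij}=\max_{z\in Z_j}|H_i(z)|$. By Lemma 4(b), $|H_{ij}|\le M_{ij}$, and $M_{ij}$ is comparable to the norm of $H_i$ on $\mathbb R^{D_j}$. In particular,
$$M_{ij}\ll M_{il}\quad\text{if } j\preceq l. \tag{2}$$
Let $\Pi$ be the largest cycle product in $M$. We shall show that $\Pi\ll r$.

We may assume that $\Pi>0$. Pass to a subsequence along which each cycle product in $M$, divided by $\Pi$, converges. Call a cycle *dominant* if the limit is positive.

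**Claim.** Along a further subsequence, every dominant cycle satisfies $(-1)^{\ell-1}\prod_\alpha H_{i_\alpha i_{\alpha+1}}\gg\Pi$, where $\alpha$ runs modulo $\ell$.

If $\ell=1$, then $(*)$ gives $H_i\ge0$ on $Z_i$. So $H_{ii}\gg M_{ii}$ by Lemma 4(b).

Now let $\ell\ge2$ and put $m_\alpha=M_{i_\alpha i_{\alpha+1}}$. For $\beta\ne\alpha+1$, the step $i_\alpha\to i_\beta$ followed by the arc from $i_\beta$ to $i_\alpha$ is a cycle. It omits the edges numbered $\alpha$ and $\alpha+1$. Dominance therefore gives
$$M_{i_\alpha i_\beta}\ll m_\alpha m_{\alpha+1}=o(m_\alpha)\qquad(\beta\ne\alpha+1). \tag{3}$$
By (2) and (3), the indices $i_\alpha$ are pairwise incomparable. Let $S$ be the set of indices lying in at least two of the sets $D_{i_\alpha}$. It is a down-set containing no $i_\alpha$. By (3), $H_{i_\alpha}$ has norm $o(m_\alpha)$ on $\mathbb R^S$.

We may assume that $H_{i_\alpha}/m_\alpha$ converges on $Z_{i_{\alpha+1}}$ to a function $f_\alpha$, which is not identically zero. We show that
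$$(-1)^{\ell-1}\prod_\alpha f_\alpha(z^{\alpha+1})\ge0\quad\text{for all choices } z^\alpha\in Z_{i_\alpha}. \tag{4}$$
If (4) fails, there are signs $\sigma_\alpha$ with $\sigma_\alpha\sigma_{\alpha+1}f_\alpha(z^{\alpha+1})<0$ for all $\alpha$. Choose $y\in\Lambda\cap\mathbb R^S$ so that the $S$-coordinates of $z=y+\sum\sigma_\alpha z^\alpha$ lie in $(-1,1)$. Then $z_{i_\alpha}=\sigma_\alpha$, and all other coordinates of $z$ lie in $(-1,1)$. By (3),
$$z_{i_\alpha}H_{i_\alpha}(z)=m_\alpha\big(\sigma_\alpha\sigma_{\alpha+1}f_\alpha(z^{\alpha+1})+o(1)\big)<0$$
for all $\alpha$. This contradicts $(*)$ and proves (4).

Inequality (4) is strict for at least one choice. Averaging it with the weights of Lemma 4(b) proves the Claim.

Expanding the determinant over families of disjoint cycles gives
$$\det(\mathrm{Id}+H)-1=\sum_{\text{cycles}}(-1)^{\ell-1}\prod_\alpha H_{i_\alpha i_{\alpha+1}}+O(\Pi^2)\gg\Pi,$$
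since non-dominant cycles contribute $o(\Pi)$. Hence $\Pi\ll r$.

Finally, take $b=(1-r)(\mathrm{Id}+H)u$. Since $u_j\in Z_j$, we have $|(b-\mathrm{Id})_{ij}|\ll r+M_{ij}$ unless $i\prec j$. Every cycle has a step that is not of the form $i\prec j$. Using (2), absorb each run of steps $i\prec j$ into the step preceding it. This bounds every cycle product in $b-\mathrm{Id}$ by $O(r+\Pi)=O(r)$, a contradiction for large $\nu$. ∎

### Controlled matrices

Call an array $w\in[0,1]^{d\times d}$ a *gauge* if $w_{ij}w_{jl}\le w_{il}$ and $w_{ii}\ll r$. A matrix $c$ is *controlled* by $w$ if $|(c-\mathrm{Id})_{ij}|\ll w_{ij}$ for all $i,j$.

The basis in Theorem 3 is controlled: take for $w_{ij}$ the largest absolute value of a product of entries of $b-\mathrm{Id}$ along a nonempty walk from $i$ to $j$. For a fixed gauge and small $r$, we have:

* **(C1)** A cycle product is $O(r)$ if each factor is the corresponding entry of $c-\mathrm{Id}$ for some controlled $c$. In particular, the principal minors of a controlled matrix are $1+O(r)$.
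* **(C2)** Products and inverses of controlled matrices are controlled.

For inverses, note that by Cayley–Hamilton $c^{-1}-\mathrm{Id}=-(c-\mathrm{Id})c^{-1}$ is a polynomial in $c-\mathrm{Id}$ with bounded coefficients and no constant term.

The transpose of a gauge is a gauge. So if a lattice has a controlled basis, then so does its dual.

## 3. Reductions

Put
$$a_T=\begin{pmatrix}T^{1/m}\mathrm{Id}&0\\0&T^{-1/n}\mathrm{Id}\end{pmatrix},\qquad U_A=\begin{pmatrix}\mathrm{Id}&A\\0&\mathrm{Id}\end{pmatrix},\qquad \Lambda_A=U_A\mathbb Z^d .$$
Define the following subsets of the torus $\mathbb T^{mn}$:
$$S(T,r)=\{A:a_T\Lambda_A\in K_r\},\qquad E(T,r)=\bigcup_{4^{-mn}T\le T'\le T}S(T',r).$$
Write
$$\rho=rT^{-d/mn}.$$
We have $a_TU_Ya_T^{-1}=U_{T^{d/mn}Y}$. Hence the $\rho$-neighbourhood of $S(T,r')$ lies in $S(T,r'+nr)$, and the same holds for $E$.

We use the Dani correspondence, as in [KW]. If $A\in S(T,r)$ and $F(T)\ge dr$, then (1) has no solution at $t=(1-r)^nT$. Conversely, suppose that (1) has no solution at some large $t$. Then $A\in S(T,r)$, where $(1-r)^d=1-F(t)$ and $T=t(1-r)^{-n}$; here $r\le F(t)$. It follows that:

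* If $0<\tau'<\tau$, then $\mathrm{NI}_{m,n}(\psi)\subset\limsup E(T,T^{-\tau'})$, with $T$ running over the powers of $2$.
* If $\tau'>\tau$, there is a sequence $T\to\infty$ with $T^{\tau'}F(T)\to\infty$. Along it, $\limsup E(T,CT^{-\tau'})\subset\mathrm{NI}_{m,n}(\psi)$ for every constant $C$.

Our formulas are continuous in $\tau$. So from now on we take
$$0<\tau<\infty,\qquad r=T^{-\tau},\qquad T\text{ large}.$$
It suffices to prove upper bounds for $\limsup E(T,r)$ along the powers of $2$, and lower bounds for $\limsup E(T,O(r))$ along an arbitrary sequence $T\to\infty$. The lower bound for $\tau=\infty$ is treated at the end of Section 4.

The lower bounds use a variant of a lemma of Persson and Reeve [PR].

**Lemma 5.** Let $0<s\le D$ and $\rho_\nu\to0$. Let $\mu_\nu$ be finitely supported probability measures on $\mathbb T^D$ converging weakly to $f\,dx$, where $f\ge c>0$. Suppose that $\mu_\nu(B(x,\xi))\ll\xi^s$ for all $x$ and all $\xi\ge\rho_\nu$. Then the set of points within $\rho_\nu$ of $\operatorname{supp}\mu_\nu$ for infinitely many $\nu$ has dimension at least $s$.

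*Proof.* Spread each atom uniformly over the ball of radius $\rho_\nu$ about it. The bound then holds for all $\xi>0$. Multiply by step functions with values in $[0,1/c]$ that converge almost everywhere to $1/f$, and pass to a diagonal subsequence. We may thus assume that $\mu_\nu\to dx$.

Fix $s'<s$. Let $\lambda=\phi\,dx$ be a probability measure, with $\phi$ a step function, such that $\lambda(B(x,\xi))\le K\xi^{s'}$ for all balls. The measures $\lambda_\nu=\phi\mu_\nu/\mu_\nu(\phi)$ converge to $\lambda$, uniformly over balls. They also satisfy $\lambda_\nu(B(x,\xi))\ll_\phi\xi^s$. Use the second fact for small $\xi$ and the first for the remaining $\xi$. For any $\eta>0$ and all large $\nu$, we get
$$\lambda_\nu(B(x,\xi))\le(K+\eta)\xi^{s'}\quad\text{for all balls.}$$

The measure $\lambda_\nu$ again has a step function as density, and it is supported in $\operatorname{supp}\lambda\cap\operatorname{supp}\mu_\nu$. Iterate with a summable sequence of $\eta$'s, take a weak limit, and apply the mass distribution principle. ∎

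We also need an elementary inequality. If $\xi$ and $\rho_1,\dots,\rho_D$ lie in $[\rho,1]$ and $\prod\rho_j\asymp\rho^s$, then
$$\prod_j(\rho_j+\xi)\ll\xi^s. \tag{5}$$
Indeed, if $\rho_j=\rho^{\theta}$, then both $\rho_j$ and $\xi$ are at most $\xi^\theta$.

## 4. The lower bound in Theorem 2(b)

Put $m'=m/g$, $n'=n/g$, $d'=d/g$ and $L=mn/g$. To the cell $(i,j)$ of an $m\times n$ matrix attach the integer
$$e_{ij}=jm'-(i-1)n'.$$
Call the cell *null* if $e_{ij}\le0$, *central* if $0<e_{ij}<d'$, and *free* if $e_{ij}\ge d'$.

The central cells are those whose interior meets the diagonal of the $m\times n$ rectangle, so there are $d-g$ of them. The half-turn of the rectangle replaces $e_{ij}$ by $d'-e_{ij}$. Hence there are $\delta$ free cells, and the sum of $e_{ij}$ over the central cells is $d'(d-g)/2$. Since $m'$ and $n'$ are coprime, some central cell has $e_{ij}=1$.

**Lemma 6.** Let $t$ be prime. Suppose that $A_{ij}=0$ on null cells, and that $A_{ij}=c_{ij}t^{-e_{ij}}$ on central cells, where the $c_{ij}$ are integers prime to $t$. Then $A\in S(t^L,0)$, whatever its free entries are.

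*Proof.* Let $0<\|q\|<t^{m'}$. We must find $i$ with $\operatorname{dist}((Aq)_i,\mathbb Z)\ge t^{-n'}$.

For $q_j\ne0$, put $\omega_j=jm'-v_t(q_j)$, where $v_t$ is the $t$-adic valuation. Then $(j-1)m'<\omega_j\le jm'$. Let $j$ be the last index with $q_j\ne0$, and choose $i$ with $(i-1)n'<\omega_j\le in'$.

The cell $(i,j)$ is central, and no cell to its left is free. The term $A_{ij}q_j$ has exact denominator $t^h$, where $h=\omega_j-(i-1)n'\in[1,n']$. Every earlier term has as denominator a smaller power of $t$. So $(Aq)_i$ has exact denominator $t^h$. ∎

Put $t_1=T^{1/L}$, so that $\rho=t_1^{-d'-L\tau}$. Define $s_1$ by
$$\rho^{-s_1}=t_1^{1+d'(d-g)/2},\qquad\text{that is,}\qquad s_1=\frac{g+d(d-g)/2}{d+mn\tau}. \tag{6}$$
Choose a prime $t\in[t_1/2,t_1]$ uniformly, and then choose the central entries in Lemma 6 uniformly modulo $1$. The resulting measure $\mu$ on $\mathbb T^{d-g}$ tends to Lebesgue measure as $T\to\infty$. It satisfies $\mu(B(x,\xi))\ll\xi^{d-g}$ for $\xi\ge1/t_1$.

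Fix a cell with $e_{ij}=1$. Its entry determines $t$, and its possible values are $t_1^{-2}$-separated. Hence, for $\rho\le\xi\le1$, inequality (5) gives
$$\mu(B(x,\xi))\ll(\log t_1)(t_1^{-2}+\xi)\prod_{\text{other central cells}}(t_1^{-e_{ij}}+\xi)\ll(\log t_1)\,\xi^{s_1}.$$
Together, the two bounds show that Lemma 5 applies with every $s<s_1$. The $\delta$ free entries are arbitrary, so the dimension is at least $\delta+s_1$.

For $\tau=\infty$, take neighbourhoods of radius $F(t^L)t^{-d'}/(dn)$ about the same points of $\mathbb T^{d-g}$. Their limsup is nonempty by Baire's theorem. So $\mathrm{NI}_{m,n}(\psi)$ contains an affine subspace of dimension $\delta$.

This proves the lower bound in Theorem 2(b). It also proves the lower bound in Theorem 1 for $\tau\ge1/n$.

## 5. The upper bound in Theorem 1

Let $m=1$. Write $x$ for the row vector $A$, and number the coordinates of $\mathbb R^d$ as $0,1,\dots,n$. Put
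$$k=T^{1/n},\qquad \mathcal N=k^{n(n+1)/2+1}(1+rk)^{(n-1)(n+2)/2}.$$
Then $\rho=rk^{-n-1}$ and $\mathcal N\asymp\rho^{-s}$, where $s$ is the value in Theorem 1.

**Proposition 7.** The set of $x\in\mathbb T^n$ for which $a_{T'}\Lambda_x$ has a controlled basis, for some $T'\asymp T$ and some gauge, can be covered by $O(k^\varepsilon\mathcal N)$ balls of radius $\rho$.

By Theorem 3 and the Hausdorff–Cantelli lemma, this gives the upper bound for linear forms. After the two blocks of coordinates are interchanged, the dual of $a_T\Lambda_x$ is the corresponding lattice for the $n\times1$ matrix $-x^{\top}$. So the proposition gives the upper bound for vectors too.

*Proof.* Write the basis as
$$b=a_{T'}U_x\gamma,\qquad \gamma=\begin{pmatrix}p_0&p\\ v&Q\end{pmatrix}\in\mathrm{SL}_d(\mathbb Z),$$
and put $Q_{i0}=v_i$. Then $b_{ij}=T'^{-1/n}Q_{ij}$ for $i\ge1$. Moreover,
$$x=-pQ^{-1}+T'^{-1}(b_{01},\dots,b_{0n})Q^{-1},\qquad \|Q^{-1}\|\ll1/k.$$
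The pair $(v,Q)$ determines $pQ^{-1}$ modulo $\mathbb Z^n$.

For $i\ge1$ and $j\ne i$, give the edge $i\to j$ the weight $|Q_{ij}|/(Ck)$. Here $C$ is a constant so large that all weights are at most $1$. Let $W_j$ be the largest product of weights along a path from $j$ to $0$, and put $W_0=1$. By (C1), $|b_{0j}|\ll r/\max(r,W_j)$. So it suffices to prove
$$\sum_{(v,Q)}\ \prod_{j=1}^n\frac1{\max(r,W_j)}\ll k^\varepsilon\mathcal N, \tag{7}$$
where the sum is over the pairs that occur.

By (C1), the diagonal of $Q$ can be chosen in $O(k(1+rk)^{n-1})$ ways. For $1\le i<j\le n$ we have $|Q_{ij}Q_{ji}|\ll rk^2$, so the number of choices for the pair $(Q_{ij},Q_{ji})$ is
$$\ll k^{1+\varepsilon}(1+rk). \tag{8}$$

**Case $rk\ge1$.** We have $W_j\gg|v_j|/k$ and
$$\sum_{|v_j|\ll k}\frac1{\max(r,|v_j|/k)}\ll k\log k .$$
Multiplying these bounds gives (7).

**Case $rk<1$.** Every vertex has a path of positive weight to $0$. Otherwise, let $S$ be the set of vertices with no such path. The rows of $\gamma$ indexed by $S$ are supported in the columns indexed by $S$, so the corresponding principal minor of $\gamma$ is $\pm1$. By (C1) it is $\asymp k^{|S|}$, a contradiction.

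Choose a tree of optimal paths rooted at $0$. Fix this tree and the dyadic sizes of its edge weights; there are $O(k^\varepsilon)$ possibilities.

Consider a vertex $j\geq1$, with tree path $j=j_0,j_1,\dots,j_h=0$ and edge weights $\omega_1,\dots,\omega_h\gg1/k$. Put $P_l=\omega_1\cdots\omega_l$, so that $P_h=W_j$. Optimality and (C1) give, respectively,
$$|Q_{jj_l}|\ll kP_l\le k\omega_l\quad(1\le l\le h),\qquad |Q_{j_lj}|\ll rk/P_l\quad(1\le l<h). \tag{9}$$
We claim that the entries in (9) can be chosen in
$$O\big(k^{h+\varepsilon}\max(r,W_j)\big) \tag{10}$$
ways.

If $P_l\ge rk$ for all $1\le l<h$, then (9) gives $O(\prod_l k\omega_l)=O(k^hW_j)$ choices.

Otherwise, let $c<h$ be the first index with $P_c<rk$. The entries with $l\le c$ have $O(k^cP_c\cdot rk/P_c)=O(k^{c+1}r)$ choices. Each pair with $c<l<h$ has $O(k^{1+\varepsilon})$ choices, by (8). The entry $Q_{j0}$ has $O(1+kW_j)$ choices. The total is $O(k^{h+\varepsilon}(r+rkW_j))$, which proves (10).

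Multiply (10) over all $j$. Use (8) for the pairs of vertices in which neither is an ancestor of the other. Each of the $n(n+1)/2$ pairs of vertices contributes one factor $k^{1+\varepsilon}$, the diagonal contributes $k$, and the factors $\max(r,W_j)$ cancel those in (7). ∎

## 6. The lower bound in Theorem 1 for τ < 1/n

Keep the notation $k,\mathcal N,s$, and put $H=\lfloor rk\rfloor\asymp k^{1-n\tau}$. Let $\mathcal Q$ be the set of integer $n\times n$ matrices such that, for some multiple $K$ of $H$ in $[k/2,2k/3]$,
$$K\le Q_{ii}<K+H,\qquad 0\le Q_{ij}<H\ \ (i>j),\qquad 0\le Q_{ij}<k\ \ (i<j).$$
Then $|\mathcal Q|\asymp\mathcal N/k^n$. For $Q\in\mathcal Q$ we have $\|Q^{-1}\|\ll1/k$ and
$$N:=\det Q=K^n(1+O(r))\in[4^{-n}T,T].$$

**Lemma 8.** The group $\mathbb Z^n/Q\mathbb Z^n$ is cyclic for a proportion $\gg1$ of the matrices $Q\in\mathcal Q$.

*Proof.* We follow the idea of Ekedahl's sieve [Ek]. Fix $K$. The entries of $Q$ are then independent and uniform on intervals of length at least $H$. The group is cyclic unless $Q$ has corank at least $2$ modulo some prime $p$. Call such a prime *bad*.

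If $p$ is bad, there is a minor $\Delta_0\not\equiv0\pmod p$, possibly empty, with two bordering minors $\Delta_1\equiv\Delta_2\equiv0\pmod p$ that use different extra rows and different extra columns. Fix the positions of these minors, and condition on all entries except the two corner entries. Each $\Delta_i$ is then an affine function of its own corner entry, with slope $\pm\Delta_0$. So a prime $p\le H$ is bad with probability $O(p^{-2})$.

Next consider the primes $p>H$. Given $\Delta_0\ne0$, the event $\Delta_1=0$ has probability $O(1/H)$. If $\Delta_1\ne0$, it has $O(1)$ prime factors exceeding $H$. Each such factor not dividing $\Delta_0$ divides $\Delta_2$ with probability $O(1/H)$.

Let $\pi_p<1$ be the proportion of matrices over $\mathbb F_p$ with corank at least $2$. As above, $\pi_p\ll p^{-2}$. For fixed $z$, the probability that no prime is bad is at least
$$\prod_{p\le z}(1-\pi_p)-O(1/z)-o(1).$$
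Taking $z$ large proves the lemma. ∎

Consider all pairs $(Q,x)$ such that $Q\in\mathcal Q$, $x\in\mathbb T^n$, and the map $q\mapsto xq \bmod 1$ has kernel exactly $Q\mathbb Z^n$. Each $Q$ with cyclic quotient occurs in $\varphi(N)$ pairs. So there are $\gg\mathcal N/\log k$ pairs. Let $\mu$ be the distribution of $x$ for a uniformly chosen pair.

For such a pair, $a_N\Lambda_x$ has a basis
$$\begin{pmatrix}1&0\\ *&N^{-1/n}Q\end{pmatrix},$$
and $N^{-1/n}Q$ is $\mathrm{Id}+O(r)$ times an upper triangular unipotent matrix. Hence $a_N\Lambda_x\in(\mathrm{Id}+O(r))K_0$, and $x\in E(T,O(r))$. Since $K_0$ is closed under duality, $-x^\top$ lies in the corresponding set for vectors. It remains to verify the hypotheses of Lemma 5.

**Large scales.** Fix $Q$, and let $q\ne0$ have order $h$ modulo $Q\mathbb Z^n$. Then $h\gg k/\|q\|$. As $x$ varies, $xq \bmod 1$ is uniformly distributed on the reduced fractions with denominator $h$. Evaluating the Ramanujan sum, the mean of $e^{2\pi ixq}$ has modulus at most $1/\varphi(h)$. Therefore
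$$|\hat\mu(q)|\ll(\|q\|/k)^{1/2}.$$
By the Erdős–Turán–Koksma inequality, $\mu$ tends to Lebesgue measure, and there is $c>0$ such that
$$\mu(B(y,\xi))\ll\xi^n\qquad\text{for }\xi\ge k^{-c}. \tag{11}$$

**Small scales.** Let $\mathcal B_n=\{q\in\mathbb Z^n:\|q\|\le k\}$. For $j<n$, let
$$\mathcal B_j=\{q\in\mathcal B_n:|q_i|\le H\text{ for }i\ge j\}.$$
Then $\prod_j(k|\mathcal B_j|)\asymp\mathcal N$. Put
$$R_j(x,\eta)=\#\{(p,q)\in\mathbb Z\times\mathcal B_j:|p+xq|\le\eta\}.$$

Fix $Q$ and average over $x$. A vector $q$ of order $h>1$ contributes at most $2\eta h/\varphi(h)\ll\eta\log k$, because $p+xq$ is then a *nonzero* multiple of $1/h$. Only $O(1)$ vectors in $\mathcal B_j$ have order $1$. So the mean of $R_j(x,\eta)$ is $O((1+\eta|\mathcal B_j|)\log k)$.

Call $x$ *good* if
$$R_j(x,\eta)\le(1+\eta|\mathcal B_j|)\log^3k$$
for all $j$ and all dyadic $\eta\in[k\rho,8nk]$. By Markov's inequality, the good points have $\mu$-measure $1-O(1/\log k)$. Let $\mu'$ be $\mu$ conditioned on the good points. It still tends to Lebesgue measure and satisfies (11).

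Let $x$ be good and let $\rho\le\xi\le1$. We count the pairs $(Q',x')$ with $\|x'-x\|\le2\xi$, working with lifts to $\mathbb R^n$. Such a pair is determined by $Q'$ and the integer vector $p'=-x'Q'$. Each column $Q'_j$ satisfies
$$|p'_j+xQ'_j|\le2nk\xi .$$
So $(p'_n,Q'_n)$ has at most $R_n(x,2nk\xi)$ possible values, and it determines $K$. Given $K$, the difference of two possible values of $(p_j',Q_j')$, for $j<n$, is counted by $R_j(x,4nk\xi)$.

Any ball of radius $\xi$ and positive $\mu'$-measure lies in such a ball $B(x,2\xi)$. Hence, by (5),
$$\mu'(B(y,\xi))\ll(\log k)^{3n+1}\prod_{j=1}^n\Big(\frac1{k|\mathcal B_j|}+\xi\Big)\ll(\log k)^{3n+1}\xi^s .$$
Together with (11), this shows that Lemma 5 applies with every exponent less than $s$. Theorem 1 is proved. ∎

## 7. The upper bound in Theorem 2(b)

Let $\tau>d^2$, and use the notation of Section 4. Write $[d]=I\sqcup J$, where $I$ indexes the rows of $A$ and $J$ indexes its columns.

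For a rational matrix $A_0$ and $S\subset[d]$, let $N(S)$ be the covolume of $\Lambda_{A_0}\cap\mathbb R^S$. This lattice meets $\mathbb R^I$ in $\mathbb Z^{S\cap I}$, and it projects onto
$$\{q\in\mathbb Z^{S\cap J}:(A_0q)_i\in\mathbb Z\text{ for all }i\in I\setminus S\}.$$
So $N(S)$ is the order of the subgroup of $(\mathbb Q/\mathbb Z)^{I\setminus S}$ generated by the columns of $A_0$ indexed by $S\cap J$. In particular, every $N(S)$ is an integer dividing $N(J)$. Adding a column to $S$ multiplies $N(S)$ by an integer, and adding a row divides it by an integer.

For a positive integer $t$, put $N=t^L$ and
$$\mathcal R_t=\{A_0\in(\mathbb Q/\mathbb Z)^{m\times n}:N(J)=N,\ a_N\Lambda_{A_0}\in K_0\}.$$
If $A_0\in\mathcal R_t$, then $NA_0$ is integral. Hence $|\mathcal R_t|\le N^{mn}$.

Each $A_0\in\mathcal R_t$ carries the partial order of the lattice $a_N\Lambda_{A_0}$. By Lemma 4(a), its down-sets are the sets $S$ with
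$$N(S)=t^{\,m'|S\cap J|-n'|S\cap I|}. \tag{12}$$
Let $u$ be a reduced Hajós basis of this lattice. Let $\lambda(A_0)$ be the least value of $|u_{ij}|$ over the covering relations, or $1$ if there are none. By Lemma 4(c), it does not depend on the choice of $u$.

### Step 1. Reduction to $\mathcal R_t$

Let $A\in S(T',r)$ with $T'\asymp T$, and let $b=a_{T'}U_A\gamma$ be a controlled basis. Put
$$A_0=-\gamma_{IJ}\gamma_{JJ}^{-1},\qquad X=b_{IJ}b_{JJ}^{-1}=T'^{\,d/mn}(A-A_0).$$
By (C2), the matrices
$$U_X=\begin{pmatrix}\mathrm{Id}&b_{IJ}\\0&b_{JJ}\end{pmatrix}\begin{pmatrix}\mathrm{Id}&0\\0&b_{JJ}\end{pmatrix}^{-1}\quad\text{and}\quad b'=U_{-X}b=a_{T'}U_{A_0}\gamma$$
are controlled. Also $b'_{IJ}=0$.

Since $\det\gamma_{JJ}\asymp T$, every nonzero entry of $b'$ has modulus $\gg1/T$. As $r=o(T^{-d})$, (C1) shows that the nonzero off-diagonal entries of $b'$ contain no cycle. So $b'$ is upper triangular for an ordering in which $J$ precedes $I$.

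The diagonal entries of $U_{A_0}\gamma$ are therefore ratios of successive values $N(S)$. For $j\in J$ they are integers $l_j=T'^{1/n}(1+O(r))$. For $i\in I$ they are reciprocals of integers $k_i=T'^{1/m}(1+O(r))$. Since $rT\to0$, all the $l_j$ equal one integer $l$, and all the $k_i$ equal one integer $k$. The determinant is $1$, so $N(J)=l^n=k^m$. This number is an $L$-th power $N=t^L=T'(1+O(r))$. Thus $A_0\in\mathcal R_t$ with $t\asymp t_1$.

The Hajós matrix $a_{N/T'}b'$ is controlled, and we reduce it by column operations. An operation on the entry $(i,j)$ is needed only when that entry exceeds $\frac12$ in modulus. In that case $w_{ij}\gg1$, so the elementary matrix used is controlled. We obtain a reduced basis $u$ that is controlled by the same gauge as $U_X$.

### Step 2. Covering the matrices attached to one $A_0$

Take a linear extension of $\preceq$, and renumber the rows and the columns in its order. Its initial segments are down-sets. If row $i$ precedes column $j$, apply (12) to the initial segment ending at row $i$. Since $N(S)\ge1$, we get $(j-1)m'\ge in'$, so the cell $(i,j)$ is free.

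Thus at most $\delta$ cells have their row before their column. Call $A_0$ *extremal* if exactly $\delta$ cells do so for some linear extension. This property depends only on $\preceq$.

Put $\theta=r\lambda(A_0)^{-d}$. Regard a set $\mathcal C$ of cells as edges from rows to columns, and add the covering relations as edges. If this graph has a cycle, then (C1) and the boundedness of $X$ give
$$\prod_{(i,j)\in\mathcal C}|X_{ij}|\ll\theta.$$
If it has no cycle, then some linear extension puts the row of every cell of $\mathcal C$ before its column. Consequently, any $\delta+1$ entries of $X$ have product $O(\theta)$. If $A_0$ is not extremal, the same holds for any $\delta$ entries.

We have $g+d(d-g)/2\le d^2/2$ and $mn\ge d/2$, so $s_1<d/\tau<1/d$. Fix $\alpha\in(s_1,1/d)$. Define the *cost* of a cover to be the sum of the $(\delta+\alpha)$-th powers of its diameters.

Sort the matrices $X$ by the dyadic sizes of the numbers $\max(r,|X_{ij}|)$. This places them in $O(T^\varepsilon)$ boxes. A box with sides $\xi_1\ge\xi_2\ge\cdots$ can be covered by cubes of side $\xi_{\delta+1}$ at cost
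$$\ll\xi_1\cdots\xi_\delta\,\xi_{\delta+1}^\alpha .$$
This is always $O(\theta^\alpha)$, and it is $O(\theta)$ if $A_0$ is not extremal. Rescaling, we can cover the matrices $A$ attached to $A_0$ at cost
$$\ll T^{\varepsilon-(\delta+\alpha)d/mn}\cdot\begin{cases}r^\alpha\lambda(A_0)^{-1}&\text{if $A_0$ is extremal},\\ r\lambda(A_0)^{-d}&\text{otherwise}.\end{cases} \tag{13}$$

### Step 3. The quantity $\lambda$ is rarely small

Let $j$ cover $i$, and let $v$ be an integer prime to $N$. Define $A_0'$ as follows. If $i\in I$, multiply row $i$ of $A_0$ by $v$. If $i\in J$, multiply column $i$ by the inverse of $v$ modulo $N$.

All the numbers $N(S)$ are unchanged. So $a_N\Lambda_{A_0'}$ has a full chain of coordinate subspaces of covolume one. Hence $A_0'\in\mathcal R_t$, with the same partial order.

Multiplying the $i$-th coordinate by $v$ maps $\Lambda_{A_0}$ into $\Lambda_{A_0'}$. Lemma 4(c) then gives
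$$u'_{ij}\equiv vu_{ij}\pmod 1.$$
Taking $v=N+1$ shows that $u_{ij}$ is rational, with denominator $h>1$ dividing $N$. In particular, $\lambda\ge1/N$.

As $v$ runs over $(\mathbb Z/N)^\times$, the number $u'_{ij}$ is uniformly distributed modulo $1$ on the reduced fractions with denominator $h$. So the mean of $|u_{ij}'|^{-1}$ is $O(h\log h/\varphi(h))$. It follows that $\lambda^{-1}$ has mean $O(T^\varepsilon)$ over the elements of $\mathcal R_t$ with any given partial order. The same then holds over the extremal elements.

### Step 4. Counting extremal matrices

We show that the number of extremal $A_0\in\mathcal R_t$ is
$$\ll T^{\varepsilon+\delta d/mn}\,t^{d'(d-g)/2}. \tag{14}$$
The count of non-free entries below is analogous to the bound of Dąbrowski and Reeder [DR] for Kloosterman sets.

Fix the linear extension, and renumber so that row $i$ precedes column $j$ exactly when $(i,j)$ is free. Let $N(i,j)$ be the value of $N(S)$ when $S$ consists of the first $i$ rows and the first $j$ columns. These numbers divide $N$, so we may fix them all at the cost of a factor $T^\varepsilon$. Note that $N(m,j)=N(i,0)=1$.

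*Non-free entries.* Choose them column by column from the left, and from the bottom up within each column. When we reach $(i,j)$, all the other entries in rows $\ge i$ and columns $\le j$ are known.

Let $G\subset(\mathbb Q/\mathbb Z)^{\{i,\dots,m\}}$ be the group generated by the first $j-1$ columns. The $j$-th column has order $h_1=N(i-1,j)/N(i-1,j-1)$ modulo $G$. The subgroup of $G$ supported on coordinate $i$ has order $h_2=N(i-1,j-1)/N(i,j-1)$. Hence the difference of two possible values of the entry is killed by $h_1h_2$. So the entry has at most
$$N(i-1,j)/N(i,j-1)$$
possible values.

Let the initial segment of length $c$ contain $i_c$ rows and $j_c$ columns. Among the cells with $i+j=c+1$, the non-free ones are those with $i>i_c$. The product of the above ratios over these cells telescopes to $N(i_c,j_c)$. By (12), this equals $t^{f_c}$, where
$$f_c=j_cm'-i_cn'\equiv cm'\pmod{d'}.$$

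We have $0\le f_c<d'$. Indeed, adding a row decreases $f_c$. If column $j$ is added after exactly $i$ rows, then $i<m$ and the cell $(i+1,j)$ is not free, so the new value is $e_{i+1,j}<d'$.

As $c$ runs from $0$ to $d-1$, the number $f_c$ therefore takes each of the values $0,\dots,d'-1$ exactly $g$ times. So the non-free entries have at most $t^{d'(d-g)/2}$ choices.

*Free entries.* It suffices to show that a cube of side $T^{-d/mn}$ contains $O(1)$ points of $\mathcal R_t$. Let $A_0$ and $A_0'$ be two such points, and let $u'=a_NU_{A_0'}\gamma'$ be a reduced basis. Since $J$ is a down-set, $u'_{IJ}=0$. Thus $\gamma'$ determines $A_0'=-\gamma'_{IJ}(\gamma'_{JJ})^{-1}$. On the other hand, $a_NU_{A_0}\gamma'$ is a bounded basis of the fixed lattice $a_N\Lambda_{A_0}\in K_0$. There are $O(1)$ such bases. This proves (14).

### Step 5. Summation

Sum (13) over $t\asymp t_1$ and $A_0\in\mathcal R_t$. By Step 3, (14) and (6), the extremal matrices contribute $O(T^\varepsilon\rho^{\alpha-s_1})$. The other matrices contribute $O(T^{\varepsilon+1+mn+d-\tau})$, and $1+mn+d\le d^2<\tau$.

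Both bounds are summable over the powers of $2$. So the dimension is at most $\delta+\alpha$. Letting $\alpha\downarrow s_1$ completes the proof of Theorem 2(b). ∎

## 8. Proof of Theorem 2(a)

Let $\mathcal X$ be the space of unimodular lattices in $\mathbb R^d$, with Haar probability measure $\mathrm{vol}$. We use two published results.

* **Measure estimate** [KSY, Theorem 1.3]. As $r\to0$,
$$\mathrm{vol}(K_r)\asymp r^{\kappa+1}\log^{d(d-1)/2}(1/r).$$

* **Effective equidistribution** ([KM]; see [BG, Theorem 2.2] for the dependence on $\phi$). There are $\ell,\eta>0$ with the following property. Let $f\in C_c^\infty(\mathbb R^{m\times n})$ and let $\Omega\subset\mathcal X$ be compact. For all $\Lambda\in\Omega$, all $R\ge1$ and all smooth $\phi$ supported in $\Omega$,
$$\int f(Y)\phi(a_RU_Y\Lambda)\,dY=\int f\int\phi+O_{f,\Omega}\big(\|\phi\|_{C^\ell}R^{-\eta}\big). \tag{15}$$

Let $s$ be the value in Theorem 2(a), so that $\rho^{-s}=r^\kappa\rho^{-mn}$.

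**Upper bound.** The $\rho$-neighbourhood of $E(T,r)$ lies in a union of $O(1/r)$ sets $S(T',Cr)$ with $T'\asymp T$. By convolution, choose $\phi$ with
$$1_{K_{Cr}}\le\phi\le1_{K_{2Cr}},\qquad \|\phi\|_{C^\ell}\ll r^{-\ell}.$$
For small $\tau$, (15) and the measure estimate show that each of these sets has Lebesgue measure $O(T^\varepsilon r^{\kappa+1})$. So $E(T,r)$ can be covered by $O(T^\varepsilon\rho^{-s})$ balls of radius $\rho$.

**Lower bound.** Consider the compact set
$$\mathcal M=\{U_Xa_\theta u\mathbb Z^d:\ \|X\|\le1,\ 1\le\theta\le2,\ u\text{ lower triangular unipotent}\}.$$
It contains a submanifold of dimension $mn+1+d(d-1)/2$, that is, of codimension $\kappa-mn$. So there is a smooth $\phi$, supported in the $r$-neighbourhood of $\mathcal M$, with
$$0\le\phi\le1,\qquad \int\phi\gg r^{\kappa-mn},\qquad \|\phi\|_{C^\ell}\ll r^{-\ell}.$$

Put $\Delta=T^{-d/mn}$. If $\phi(a_T\Lambda_A)>0$, then $a_T\Lambda_A=(\mathrm{Id}+O(r))U_Xa_\theta u\mathbb Z^d$, with $X,\theta,u$ as above. It follows that
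$$a_{T/\theta}\Lambda_{A-\Delta X}\in(\mathrm{Id}+O(r))K_0.$$
So $A$ is within $\Delta$ of $E(T,Cr)$, for a constant $C$.

Fix $C_1$ with $C_1\eta>\ell+\kappa$ and $C_1d>\kappa$, and assume that $C_1\tau<1$. Choose $R\asymp r^{-C_1}$ so that $\Delta_1=R^{d/mn}\Delta$ is the reciprocal of an integer. Divide $\mathbb T^{mn}$ into cubes of side $\Delta_1$.

Fix a compact set $\Omega_0\subset\mathcal X$ with nonempty interior. Call a cube *good* if it contains some $A$ with $a_{T/R}\Lambda_A\in\Omega_0$. Since $T/R\to\infty$, (15) shows that the good cubes asymptotically fill at least a fixed positive proportion of every ball.

If $A_1$ is the centre of a good cube, then $a_{T/R}\Lambda_{A_1}$ lies in a fixed compact set, and
$$a_T\Lambda_{A_1+\Delta_1Y}=a_RU_Y\,a_{T/R}\Lambda_{A_1}.$$
By (15), a proportion $\gg r^{\kappa-mn}$ of the middle half of the cube lies within $\Delta$ of $E(T,Cr)$. So in every good cube we can choose the same number $\asymp r^{\kappa-mn}R^d$ of $\Delta$-separated points of $E(T,Cr)$. In total there are $\asymp\rho^{-s}$ points. Let $\mu$ be the uniform measure on them.

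For $\xi\ge\Delta_1$ we have $\mu(B(x,\xi))\ll\xi^{mn}$. Every weak limit of $\mu$ therefore has a bounded density, and this density is bounded below by the distribution of the good cubes. For $\rho\le\xi\le\Delta_1$, separation gives
$$\mu(B(x,\xi))\ll\rho^s(1+\xi/\Delta)^{mn}\ll\xi^s\big(1+r^sR^{d(mn-s)/mn}\big).$$
The last factor is bounded if $C_1d(mn-s)\le mns$. This holds for small $\tau$, since $s\to mn$ as $\tau\to0$. Lemma 5, applied along a subsequence, completes the proof. ∎
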